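\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}

\title[First Betti Numbers of Higher Rank Lattices]{A Square-Root Bound for the First Betti Numbers of Higher Rank Lattices over Arbitrary Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the first Betti number of an irreducible locally symmetric manifold of higher rank is at most a constant times the square root of its volume, uniformly over all fields. The bound extends to arbitrary local systems, and to orbifolds at the cost of a polylogarithmic factor. The general bounds known before saved at most a power of the logarithm of the volume. The main input is an equivariant Golod--Shafarevich inequality for just infinite groups. We also construct Kazhdan groups whose mod $p$ homology grows linearly.
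\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a symmetric space of non-compact type, let $G$ be the identity component of its isometry group, and let $\Gamma<G$ be a lattice. For a field $\F$ we write $b_i(\Gamma;\F)=\dim_\F H^i(\Gamma;\F)$. When $\Gamma$ is torsion-free these are the Betti numbers of the manifold $X/\Gamma$, and a theorem of Gromov \cite{BGS} bounds them linearly in $\Vol(X/\Gamma)$, independently of $\F$. Kapon and Slutsky \cite{KS} recently proved such a bound for negatively curved orbifolds, again over all fields.

In rank one the linear rate is attained already in degree one, since many hyperbolic lattices virtually map onto non-abelian free groups \cite{Lub96}. For irreducible lattices of higher rank the situation is different. The rational first Betti number vanishes by the work of Kazhdan and Margulis, but $b_1(\Gamma;\F_p)$ is unbounded and is much harder to control. The following is known.

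\begin{thm}[Fr\k{a}czyk, Fr\k{a}czyk--Mellick--Wilkens, Slutsky]\label{thm:known}
Suppose that $X$ has rank at least two, and let $\Gamma_n<G$ be irreducible lattices such that $X/\Gamma_n$ converges to $X$ in the Benjamini--Schramm sense. Then
$$\sup_{\F}\ b_1(\Gamma_n;\F)=o\bigl(\Vol(X/\Gamma_n)\bigr).$$
\end{thm}

For torsion-free lattices, Fr\k{a}czyk \cite{Fr} treated the field $\F_2$, and Fr\k{a}czyk, Mellick and Wilkens \cite{FMW} treated all fields by bounding the number of generators. Slutsky \cite{Sl} allowed torsion and also obtained a rate: for manifolds of large injectivity radius $R$, his bound is a constant times
$$\Vol(X/\Gamma)\,R^{(1-\operatorname{rank}X)/2}(\log R)^2 .$$
As $R=O(\log\Vol(X/\Gamma))$, this saves at most a power of the logarithm of the volume.

Better bounds are available for special families, such as subgroups of right-angled lattices \cite{AGN} and non-uniform lattices \cite{ABFG,LS}. A logarithmic bound is expected in general, in view of Serre's conjecture on the congruence subgroup problem; see \cite{LS}. However, that conjecture is open for many uniform lattices, including the irreducible uniform lattices in $\mathrm{PSL}_2(\R)^2$. To our knowledge, no power saving was known for general higher rank lattices, or even for the finite index subgroups of an arbitrary fixed one.

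In this paper we prove a square-root bound. It needs no assumption on the injectivity radius or on congruence subgroups, and it allows twisted coefficients.

\begin{thm}\label{thm:main}
Suppose that $X$ has rank at least two. There is a constant $C$, depending only on $X$, such that for every torsion-free irreducible lattice $\Gamma<G$ and every field $\F$,
$$b_1(X/\Gamma;\F)\ \le\ C\sqrt{\Vol(X/\Gamma)}.$$
More generally, every finite-dimensional representation $V$ of $\Gamma$ over any field satisfies
$$\dim H^1(\Gamma;V)\ \le\ C\sqrt{\Vol(X/\Gamma)}\,\dim V .$$
For irreducible lattices with torsion, the last inequality holds with an additional factor $\bigl(\log(3+\Vol(X/\Gamma))\bigr)^{C}$ on the right.
\end{thm}

\begin{cor}\label{cor:main}
Let $\Gamma$ be a torsion-free lattice as in Theorem \ref{thm:main}, and let $M=X/\Gamma$.
\begin{enumerate}
\item Every solvable quotient of $\Gamma$, and in particular $H_1(M;\Z)$, is generated by $O_X\bigl(\sqrt{\Vol(M)}\bigr)$ elements.
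\item If $X=\mathbb{H}^2\times\mathbb{H}^2$ and $M$ is compact, then $b_2(M;\F)=\chi(M)+O\bigl(\sqrt{\Vol(M)}\bigr)$, uniformly in $\F$.
\end{enumerate}
\end{cor}

The proofs of Theorem \ref{thm:known} construct short cycles or small generating sets. We argue by counting instead. The number of relations of $\Gamma$ is at most linear in the volume, whereas $d$ independent cohomology classes give about $d^2$ products. If $d^2$ is much larger than the volume, there is enough room to construct an infinite proper quotient of $\Gamma$, and Margulis' normal subgroup theorem forbids this.

Recall that an infinite group is \emph{just infinite} if all its non-trivial normal subgroups have finite index. Our main algebraic input is the following.

\begin{thm}\label{thm:algebraic}
Let $\Gamma$ be a just infinite group which has a finite presentation with $r$ relators, and let $V$ be a non-zero finite-dimensional representation of $\Gamma$ over any field.
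\begin{enumerate}
\item $\dim H^1(\Gamma;V)\le\bigl(2+2\sqrt{r+1}\bigr)\dim V$.
\item If $V$ is absolutely irreducible, then $\dim H^1(\Gamma;\End V)\le 1+2\sqrt{r+1}\,\dim V$.
\end{enumerate}
\end{thm}

Part (1) also applies over non-archimedean fields. Let $Y$ be a finite quotient of a Bruhat--Tits building of dimension at least two by a torsion-free lattice in the corresponding simple group. If $Y$ has $f$ triangles, then $b_1(Y;\F)\le2+2\sqrt{f+1}$. Part (2) gives a square-root saving in a different parameter: for a fixed higher rank lattice, the space of infinitesimal deformations of $V$ has dimension $O(\dim V)$, compared with the obvious bound $O((\dim V)^2)$.

The method goes back to Golod and Shafarevich \cite{GS}. Lubotzky \cite{Lub83} applied their inequality to lattices in $\mathrm{SL}_2(\mathbb{C})$. Wilson \cite{Wi} derived from it square-root bounds for the abelianizations of finite index subgroups in finitely presented solvable groups, among others. It is also well known that Golod--Shafarevich groups are not just infinite; see \cite{Er}. For trivial coefficients, Theorem \ref{thm:algebraic} is a form of these facts, and the new point is its consequence for higher rank lattices. We give that short argument separately in Section \ref{sec:trivial}. Twisted coefficients need an equivariant argument, because passing to the kernel of $V$ multiplies the number of relators by an uncontrolled index.

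Our results concern degree one. They do not give a power saving for the order of $H_1(\Gamma;\Z)$ or for the number of generators of $\Gamma$, for which we refer to \cite{Sl}. They also fall short of the expected logarithmic bound.

\subsection{The role of property (T)}
The vanishing of the rational first Betti number follows from property (T) whenever that property holds, so one may ask whether it also gives some saving in characteristic $p$. For abstract groups it gives none.

\begin{thm}\label{thm:kazhdan}
For every prime $p$ there are a finitely presented group $\Gamma$ with property (T), and a strictly decreasing chain of normal subgroups $\Gamma_n$ of $p$-power index, such that $b_1(\Gamma_n;\F_p)\ge[\Gamma:\Gamma_n]$ for all $n$.
\end{thm}

Lackenby \cite{La} proved that a finitely presented group with such a chain is either large or has property $(\tau)$ with respect to the chain, and he related the second case to good codes. Theorem \ref{thm:kazhdan} shows that the second case occurs for groups which are not large. The chain we construct has non-trivial intersection. We use the expander codes of Sipser and Spielman \cite{SS}; for related semidirect products of finite groups, see \cite{ALW}.

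\section{First cohomology of just infinite groups}

For a finitely generated group $\Gamma$, set
$$\kappa(\Gamma):=\sup_V\ \frac{\dim H^1(\Gamma;V)}{\dim V},$$
where $V$ ranges over the non-zero finite-dimensional representations of $\Gamma$ over all fields.

\subsection{Trivial coefficients}\label{sec:trivial}

The Golod--Shafarevich theorem, in the form due to Gasch\"utz and Vinberg, states that every non-trivial finite $p$--group $P$ satisfies $b_2(P;\F_p)>b_1(P;\F_p)^2/4$; see \cite{Er}.

\begin{prop}\label{prop:betti}
If $\Gamma$ is finitely presented and just infinite, then for every prime $p$,
$$b_1(\Gamma;\F_p)^2<4\bigl(b_2(\Gamma;\F_p)+1\bigr).$$
\end{prop}

\begin{proof}
All homology is taken over $\F_p$, and we may assume that $b_1(\Gamma)>0$. The subgroup $[\Gamma,\Gamma]\Gamma^p$ has finite index, so it contains an element $\gamma\ne1$. Put $N=\ncl{\gamma}$. Then $\bar\Gamma=\Gamma/N$ is finite and $b_1(\bar\Gamma)=b_1(\Gamma)$. In the exact sequence
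$$H_2(\Gamma)\longrightarrow H_2(\bar\Gamma)\longrightarrow N/[\Gamma,N]N^p$$
the last term is generated by $\gamma$, so $b_2(\bar\Gamma)\le b_2(\Gamma)+1$.

Let $P$ be the maximal $p$--quotient of $\bar\Gamma$. The kernel of $\bar\Gamma\to P$ has no quotient of order $p$, so the corresponding exact sequence gives $b_2(P)\le b_2(\bar\Gamma)$. Since $b_1(P)=b_1(\Gamma)$, the Golod--Shafarevich theorem completes the proof.
\end{proof}

Together with the normal subgroup theorem and Gromov's bound on $b_2$, this already gives the first inequality of Theorem \ref{thm:main}. The rest of the section does not depend on it.

\subsection{Graded algebras}

Let $E$ be a vector space of dimension $d$ over $\F$, and let $T=\bigoplus_{n\ge0}E^{\otimes n}$ be its tensor algebra. Given subspaces $R_n\subset E^{\otimes n}$ for $n\ge2$, let $I$ be the two-sided ideal they generate, and put $A=T/I=\bigoplus A_n$. We recall the graded inequality of \cite{GS} in the form we need.

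\begin{lem}\label{lem:GS}
Suppose that $\dim R_n\le ab^n$ for all $n\ge2$, where $a,b>0$. If $A_n=0$ for some $n$, then $d<b\,(1+2\sqrt a)$.
\end{lem}

\begin{proof}
Since $I=\sum_jR_jT+EI$, for every $n\ge1$ there is an exact sequence
$$\bigoplus_{j=2}^{n}R_j\otimes A_{n-j}\longrightarrow E\otimes A_{n-1}\longrightarrow A_n\longrightarrow0 .$$
The algebra $A$ is generated in degree one, so the hypothesis makes $H(t)=\sum_n(\dim A_n)t^n$ a polynomial. Counting dimensions in the exact sequence gives
$$H(t)\Bigl(1-dt+\sum_{j\ge2}ab^jt^j\Bigr)\ge1\qquad\text{for }0<t<1/b .$$
Hence the second factor is positive. Substituting $t=s/b$, we obtain
$$\frac db<\frac1s+\frac{as}{1-s}\qquad\text{for }0<s<1 .$$
Now take $s=1/(1+\sqrt a)$.
\end{proof}

We write $\widehat T=\prod_nE^{\otimes n}$ and $\widehat A=\prod_nA_n$ for the completions. In either of them, $\mm^k$ denotes the ideal of series with no terms of degree less than $k$. Note that $1+\mm$ is a group, and that $\widehat A/\mm^2=\F\oplus E$.

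\begin{lem}\label{lem:finite}
Let $B$ be a finite-dimensional subalgebra of the matrix algebra $M_k(\widehat A)$. If $B$ maps onto $M_k(\widehat A/\mm^2)$, then $A_n=0$ for some $n$.
\end{lem}

\begin{proof}
Every element of $M_k(E)$ is the linear term of an element of $B\cap M_k(\mm)$. Taking sums of $n$--fold products, we see that every element of $M_k(A_n)$ is the degree $n$ term of an element of $B\cap M_k(\mm^n)$. Thus $\sum_n\dim M_k(A_n)\le\dim B$.
\end{proof}

\subsection{Reduction to finite fields}

From now on $\Gamma=\langle S\mid\mathcal R\rangle$ is a finite presentation of a just infinite group, $|\mathcal R|=r$, and $\Phi$ is the free group on $S$.

\begin{lem}\label{lem:reduction}
It suffices to prove Theorem \ref{thm:algebraic} for absolutely irreducible representations over finite fields.
\end{lem}

\begin{proof}
Fix a basis for $\rho:\Gamma\to\mathrm{GL}(V)$. The space $H^1(\Gamma;V)$ is the middle cohomology of a complex $V\to V^S\to V^{\mathcal R}$. The entries of its two matrices lie in the ring generated by the entries of $\rho(s)^{\pm1}$, $s\in S$. Adjoin to this ring the inverse of a non-zero minor of maximal size of each matrix. The result is a finitely generated domain, so its quotient by a maximal ideal is a finite field. Reduction modulo this ideal preserves both ranks, and hence $\dim H^1$.

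The same applies to $\End V$. Absolute irreducibility means that $\rho(\Gamma)$ spans $\End V$, and it is preserved if we invert one more determinant. This settles the reduction for part (2).

For part (1), enlarge the finite field so that all composition factors of $V$ are absolutely irreducible. By the long exact sequence, $\dim H^1(\Gamma;V)$ is at most the sum of the corresponding dimensions for the composition factors.
\end{proof}

\subsection{Proof of Theorem \ref{thm:algebraic}(1)}

Let $V$ be absolutely irreducible of dimension $v$ over a finite field $\F$. Let $Q$ be the image of $\rho:\Gamma\to\mathrm{GL}(V)$, and let $N$ be its kernel.

Aschbacher and Guralnick \cite[Thm.~A]{AG} proved that $|H^1(Q;W)|<|W|$ for every faithful irreducible module $W$ of a finite group $Q$ over a prime field. Their proof uses the classification of finite simple groups, which enters this paper only here. Over the prime field, $V$ is a direct sum of copies of one such module, so $\dim H^1(Q;V)\le v$.

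Let $m$ be the dimension of the image of the restriction map $H^1(\Gamma;V)\to\operatorname{Hom}(N,V)$. By the inflation--restriction sequence,
\begin{equation}\label{eq:infres}
\dim H^1(\Gamma;V)\le m+v .
\end{equation}
We may assume that $m>0$. Choose cocycles $c_1,\dots,c_m$ whose restrictions to $N$ are linearly independent, and combine them into one cocycle
$$c=(c_1,\dots,c_m):\Gamma\longrightarrow E:=V^m .$$

\begin{claim}\label{claim:span}
The set $c(N)$ spans $E$ over $\F$.
\end{claim}

\begin{proof}
We have $c(gng^{-1})=g\,c(n)$ for $g\in\Gamma$ and $n\in N$, so the span is a submodule of $V^m$. Since $V$ is absolutely irreducible, a proper submodule is annihilated by a non-zero map of the form $(y_i)\mapsto\sum\lambda_iy_i$ with $\lambda_i\in\F$. This would be a linear relation among the restrictions of the $c_i$.
\end{proof}

\smallskip\noindent
\textbf{Lifting the cocycle.}
The group $Q$ acts on $\widehat T=\prod E^{\otimes n}$ by automorphisms that preserve the degree. Define a homomorphism
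$$\varphi:\Phi\longrightarrow(1+\mm)\rtimes Q,\qquad\varphi(s)=\bigl(1+c(s),\rho(s)\bigr)\quad(s\in S).$$
Modulo $\mm^2$, it is the pull-back of the homomorphism $(c,\rho):\Gamma\to E\rtimes Q$. As $E\rtimes Q$ is finite and $\Gamma$ is infinite, the kernel of $(c,\rho)$ contains an element $\gamma\ne1$.

Let $\mathcal R'$ consist of $\mathcal R$ and a word representing $\gamma$. For $w\in\mathcal R'$ we then have
$$\varphi(w)=\Bigl(1+\sum_{n\ge2}u_{w,n},\ 1\Bigr),\qquad u_{w,n}\in E^{\otimes n}.$$

\smallskip\noindent
\textbf{Counting the relations.}
Let $R_n\subset E^{\otimes n}$ be the $Q$--submodule generated by the vectors $u_{w,n}$, $w\in\mathcal R'$. As a $Q$--module, $E^{\otimes n}$ is a direct sum of copies of $V^{\otimes n}$. Hence $\F[Q]$ acts on it through a subalgebra of $\End(V^{\otimes n})$, and every cyclic submodule has dimension at most $v^{2n}$. Therefore
\begin{equation}\label{eq:count}
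\dim R_n\le(r+1)\,v^{2n}.
\end{equation}
This bound depends neither on $m$ nor on $|Q|$.

\smallskip\noindent
\textbf{Finiteness.}
Let $A$ be the graded algebra defined by the spaces $R_n$. These spaces are $Q$--invariant, so $Q$ acts on $\widehat A$, and $\varphi$ induces a homomorphism
$$\Gamma/\ncl{\gamma}\longrightarrow(1+\mm)\rtimes Q,$$
where now $\mm\subset\widehat A$. Its source is finite because $\Gamma$ is just infinite. So the image of $N$ is a finite subgroup of $1+\mm$, and its linear span is a finite-dimensional subalgebra of $\widehat A$. By Claim \ref{claim:span}, this subalgebra maps onto $\F\oplus E$. Lemma \ref{lem:finite} now shows that $A_n=0$ for some $n$.

By \eqref{eq:count}, Lemma \ref{lem:GS} applies with $d=mv$, $a=r+1$ and $b=v^2$. It gives $m<(1+2\sqrt{r+1})\,v$, and \eqref{eq:infres} completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:algebraic}(2)}

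Again let $\rho:\Gamma\to\mathrm{GL}_v(\F)$ be absolutely irreducible, with $\F$ finite. Let $c_1,\dots,c_m$ be cocycles representing a basis of $H^1(\Gamma;\End V)$, and let $E$ be a vector space with basis $x_1,\dots,x_m$. Define
$$\varphi:\Phi\longrightarrow\mathrm{GL}_v(\widehat T),\qquad\varphi(s)=\Bigl(1+\sum_ic_i(s)x_i\Bigr)\rho(s).$$
Modulo $\mm^2$ this is a representation of $\Gamma$ with finite image. Choose $\gamma\ne1$ in its kernel and define $\mathcal R'$ as before. Let $R_n$ be spanned by the degree $n$ terms of the entries of $\varphi(w)-1$, for $w\in\mathcal R'$. Then $\dim R_n\le(r+1)v^2$, and $\varphi$ induces a homomorphism from the finite group $\Gamma/\ncl\gamma$ to $\mathrm{GL}_v(\widehat A)$. Its image spans a finite-dimensional algebra $B$.

Let $B_1$ be the image of $B$ in $M_v(\F\oplus E)$. It maps onto $M_v(\F)$ by absolute irreducibility. Hence $B_1\cap M_v(E)$ is an $M_v(\F)$--bimodule, and so equals $M_v(E')$ for some subspace $E'\subset E$.

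Suppose that a linear functional $\lambda\ne0$ on $E$ vanishes on $E'$. It maps $B_1$ to a subalgebra of $M_v(\F[\epsilon]/\epsilon^2)$ which projects isomorphically onto $M_v(\F)$. Such a subalgebra is the graph of a derivation of $M_v(\F)$, and every such derivation is inner. Thus $\sum\lambda(x_i)c_i$ is a coboundary, a contradiction.

It follows that $B_1=M_v(\F\oplus E)$. We conclude by Lemmas \ref{lem:finite} and \ref{lem:GS}, with $d=m$, $a=(r+1)v^2$ and $b=1$. \qed

\subsection{Finite extensions and solvable quotients}

\begin{lem}\label{lem:index}
If $\Delta$ has finite index in a finitely generated group $\Gamma$, then $\kappa(\Gamma)\le\kappa(\Delta)+[\Gamma:\Delta]$.
\end{lem}

\begin{proof}
A class in $H^1(\Gamma;V)$ which restricts to zero on $\Delta$ is represented by a cocycle vanishing on $\Delta$. Such a cocycle is constant on each coset $g\Delta$. So the kernel of restriction has dimension at most $[\Gamma:\Delta]\dim V$.
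\end{proof}

The next lemma is the standard counting argument of Gasch\"utz.

\begin{lem}\label{lem:solvable}
If $k>\kappa(\Gamma)+1$ is an integer, then every finite solvable quotient $L$ of $\Gamma$ is generated by $k$ elements.
\end{lem}

\begin{proof}
We use induction on $|L|$. A minimal normal subgroup $W$ of $L$ is an $\F_p[L/W]$--module for some $p$. Fix a generating $k$--tuple of $L/W$. Each of its $|W|^k$ lifts generates either $L$ or a complement of $W$, and each complement contains exactly one lift. The number of complements is at most
$$|Z^1(L/W;W)|\le|Z^1(\Gamma;W)|\le|W|^{\kappa(\Gamma)+1}<|W|^k .$$
Hence some lift generates $L$.
\end{proof}

\section{Lattices of higher rank}

We now deduce Theorem \ref{thm:main} by bounding the number of relators in terms of the volume. Throughout, $X$ has rank at least two, $\Gamma<G$ is an irreducible lattice, and $\nu=\Vol(X/\Gamma)$. The letters $c$ and $C$ denote positive constants depending only on $X$, which may change from line to line.

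\subsection{Setting}

The group $G$ is semisimple, with trivial center and no compact factors. We use the following results.

\smallskip\noindent
\textbf{Normal subgroups.} The group $\Gamma$ is just infinite, by Margulis' normal subgroup theorem \cite[Ch.~IV]{Ma}.

\smallskip\noindent
\textbf{Arithmeticity.} By \cite[Ch.~IX]{Ma}, there are a number field $k$ and an adjoint absolutely simple $k$--group $\mathbf H$ such that the identity component of $\mathbf H(k\otimes\R)$ is the product of $G$ and a compact group, and $\Gamma$ is the projection of an arithmetic subgroup of $\mathbf H(k)$. If $\Gamma$ is non-uniform, the compact group is trivial.

View the Lie algebra of $\mathbf H$ as a $\Q$--vector space, of dimension $D=[k:\Q]\dim\mathbf H$. Then $\Gamma$ preserves a lattice in it, so we may regard $\Gamma$ as a subgroup of $\mathrm{GL}_D(\Z)$.

\smallskip\noindent
\textbf{Volume.} By the Kazhdan--Margulis theorem, $\nu\ge c$. The volume estimates of Borel and Prasad \cite{BP} imply that $[k:\Q]\le C\log(3+\nu)$; see \cite[\S3]{Be} and \cite{GeS}. Hence
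\begin{equation}\label{eq:degree}
D\le C\log(3+\nu).
\end{equation}

\subsection{Torsion-free lattices}

The following was conjectured by Gelander, who proved the non-uniform case \cite{Ge}.

\begin{thm}[Fr\k{a}czyk--Hurtado--Raimbault {\cite[Thm.~A]{FHR}}]\label{thm:FHR}
If $\Gamma$ is arithmetic and torsion-free, then $X/\Gamma$ is homotopy equivalent to a simplicial complex with at most $C\nu$ vertices, each of degree at most $C$.
\end{thm}

In particular, $\Gamma$ has a finite presentation with at most $C\nu$ relators, one for each triangle.

\subsection{Lattices with torsion}

To avoid the singularities of $X/\Gamma$ we work on the manifold $\Gamma\backslash G$. The use of Dobrowolski's theorem below follows the idea of \cite{GV}.

\begin{prop}\label{prop:torsion}
The lattice $\Gamma$ has a subgroup of index at most $C$ which admits a finite presentation with at most $C\nu\,(\log(3+\nu))^{C}$ relators.
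\end{prop}

\begin{proof}
\textbf{Case 1: $\Gamma$ is non-uniform.}
Here $D=\dim G$. The kernel of $\Gamma\to\mathrm{GL}_D(\Z/3)$ is torsion-free and has index at most $3^{D^2}$, so Theorem \ref{thm:FHR} applies to it.

\smallskip\noindent
\textbf{Case 2: $\Gamma$ is uniform.}
Fix a left-invariant Riemannian metric on $G$. We claim that, for $c$ small enough and $\varepsilon=cD^{-2}$,
\begin{equation}\label{eq:discrete}
d(g,\gamma g)\ge\varepsilon\qquad\text{for all }g\in G\text{ and }1\ne\gamma\in\Gamma .
\end{equation}
Suppose that $d(g,\gamma g)=d(1,g^{-1}\gamma g)<\varepsilon$. Then all eigenvalues of $\Ad\gamma$ on the Lie algebra of $G$ lie within $C\varepsilon$ of $1$. Let $P\in\Z[t]$ be the characteristic polynomial of $\gamma\in\mathrm{GL}_D(\Z)$. Its other roots come from the compact factor and have modulus one. So the logarithmic Mahler measure of $P$ is at most $C\varepsilon$.

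A weak form of Dobrowolski's theorem \cite{Do} says that a monic integer polynomial of degree $D$ with non-zero constant term either is a product of cyclotomic polynomials, or has logarithmic Mahler measure at least $c_0D^{-2}$, where $c_0>0$ is absolute. For small $c$, all roots of $P$ are therefore roots of unity.

A root of unity of degree at most $D$ has order at most $2D^2$. If it is not $1$, its distance from $1$ is at least $2D^{-2}$. Decreasing $c$ again, we conclude that $\Ad\gamma$ is unipotent. Elements of a uniform lattice are semisimple and $\Ad$ is faithful, so $\gamma=1$. This proves \eqref{eq:discrete}.

The closed manifold $\Gamma\backslash G$ has volume proportional to $\nu$. Put $\delta=\varepsilon/10$, and take $c$ so small that balls of radius at most $\varepsilon$ in $G$ are strongly convex. By \eqref{eq:discrete}, the $\delta$--balls around a maximal $\delta$--separated subset of $\Gamma\backslash G$ form a cover all of whose non-empty intersections are convex, hence contractible. Comparing volumes, there are at most $C\nu\delta^{-\dim G}$ balls, and each meets at most $C$ others.

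By the nerve lemma, $\pi_1(\Gamma\backslash G)$ has a presentation with at most $C\nu D^{2\dim G}$ relators. The group $\Gamma$ is the quotient of $\pi_1(\Gamma\backslash G)$ by the finitely generated group $\pi_1(G)$, which costs at most $C$ further relators. Now apply \eqref{eq:degree}.
\end{proof}

\subsection{Completing the proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If $\Gamma$ is torsion-free, then Theorems \ref{thm:algebraic}(1) and \ref{thm:FHR} give
$$\kappa(\Gamma)\le2+2\sqrt{C\nu+1}\le C\sqrt\nu,$$
where the last step uses $\nu\ge c$. In general, let $\Delta$ be the subgroup given by Proposition \ref{prop:torsion}. It is again an irreducible lattice, so it is just infinite. Theorem \ref{thm:algebraic}(1) and Lemma \ref{lem:index} give
$$\kappa(\Gamma)\le\kappa(\Delta)+C\le C\sqrt\nu\,(\log(3+\nu))^C .\qedhere$$
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
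Since $\Gamma$ is just infinite and not solvable, its solvable quotients are finite. Part (1) then follows from Lemma \ref{lem:solvable}. In part (2), $M$ is a closed orientable $4$--manifold, so Poincar\'e duality gives $b_2(M;\F)=\chi(M)-2+2b_1(M;\F)$.
\end{proof}

\section{Kazhdan groups with linear homology growth}

In this section we prove Theorem \ref{thm:kazhdan}. Let $\Lambda_n$ be the principal congruence subgroup of level $p^n$ in $\mathrm{SL}_3(\Z)$, and put $\Lambda=\Lambda_1$. The group $\Lambda$ has property (T), and each $\Lambda/\Lambda_n$ is a $p$--group.

\subsection{The construction}

By the Gilbert--Varshamov bound, there is $\delta>0$ such that for every large $D$ some subspace $\mathcal C\subset\F_p^D$ of dimension at least $3D/4$ has no non-zero vector with fewer than $\delta D$ non-zero coordinates.

Take a symmetric finite generating set of $\Lambda$ containing $1$, and list all words of a large fixed length in it as $s_1,\dots,s_D$, with repetitions. By property (T), we may assume that in every unitary representation of $\Lambda$ the operator $D^{-1}\sum s_i$ has norm at most $\delta/2$ on the orthogonal complement of the invariant vectors. Fix such a list, with $D\ge2$, and a corresponding subspace $\mathcal C$.

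Let $\mathcal X$ be the compact abelian group of all functions $x:\Lambda\times\{1,\dots,D\}\to\F_p$ such that
$$\bigl(x(g,i)\bigr)_i\in\mathcal C\quad\text{and}\quad\bigl(x(gs_i^{-1},i)\bigr)_i\in\mathcal C\qquad\text{for all }g\in\Lambda .$$
The group $\Lambda$ acts on $\mathcal X$ by $(hx)(g,i)=x(h^{-1}g,i)$. Let $\Pi$ be the group of continuous homomorphisms $\mathcal X\to\F_p$, so that $\mathcal X$ is the Pontryagin dual of $\Pi$. As a $\Lambda$--module, $\Pi$ is generated by the $D$ functionals $x\mapsto x(1,i)$. Thus $\Pi\rtimes\Lambda$ is finitely generated.

\begin{lem}\label{lem:rate}
We have $b_1(\Pi\rtimes\Lambda_n;\F_p)\ge[\Lambda:\Lambda_n]$.
\end{lem}

\begin{proof}
Write $\ell=[\Lambda:\Lambda_n]$. The $\Lambda_n$--fixed points of $\mathcal X$ are the solutions of at most $2\ell\cdot D/4$ linear equations in $\ell D$ unknowns. They form a space of dimension at least $\ell D/2\ge\ell$. Each fixed point $x$ defines a homomorphism $(u,h)\mapsto u(x)$ from $\Pi\rtimes\Lambda_n$ to $\F_p$, and this assignment is linear and injective.
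\end{proof}

\subsection{Property (T)}

Define two subsets of $\mathcal X$ by
$$U=\{x:x(1,i)\ne0\text{ for some }i\},\qquad U'=\{x:x(s_i^{-1},i)\ne0\text{ for some }i\}.$$

\begin{lem}\label{lem:distance}
If $\mu$ is a $\Lambda$--invariant probability measure on $\mathcal X$ with $\mu(\{0\})=0$, then $\mu(U\cup U')\ge\delta/2$.
\end{lem}

\begin{proof}
By ergodic decomposition we may assume that $\mu$ is ergodic. The translates of $U$ cover $\mathcal X\setminus\{0\}$, so $\alpha:=\max\{\mu(U),\mu(U')\}$ is positive. Put
$$e=\frac1D\sum_i\mu\{x(1,i)\ne0\}=\frac1D\sum_i\mu\{x(s_i^{-1},i)\ne0\},$$
where the second equality uses invariance. The choice of $\mathcal C$ gives $e\ge\delta\alpha$.

On the other hand, $x(1,i)\ne0$ implies that $x\in U\cap s_iU'$. The spectral gap in $L^2(\mu)$ therefore gives
$$e\le\frac1D\sum_i\mu(U\cap s_iU')\le\alpha^2+\frac\delta2\,\alpha .$$
Hence $\alpha\ge\delta/2$.
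\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kazhdan}]
We first show that $\Pi\rtimes\Lambda$ has property (T), using the usual argument with spectral measures. Consider a unitary representation with almost invariant vectors. As $\Lambda$ has property (T), we may take these to be $\Lambda$--invariant unit vectors $\xi_j$.

The spectral measure $\mu_j$ of $\xi_j$ for the abelian group $\Pi$ is a $\Lambda$--invariant probability measure on $\mathcal X$. For each $u\in\Pi$, almost invariance gives $\mu_j\{x:u(x)\ne0\}\to0$. Hence $\mu_j(U\cup U')\to0$, and Lemma \ref{lem:distance} shows that $\mu_j(\{0\})>0$ for large $j$. The projection of $\xi_j$ to the $\Pi$--invariant vectors is then non-zero and $\Lambda$--invariant, as required.

By a theorem of Shalom \cite{Sh}, every discrete group with property (T) is a quotient of a finitely presented group with property (T). Let $\Gamma$ be such a group mapping onto $\Pi\rtimes\Lambda$, and let $\Gamma_n$ be the preimage of $\Pi\rtimes\Lambda_n$. Then $\Gamma/\Gamma_n\cong\Lambda/\Lambda_n$, and Lemma \ref{lem:rate} gives $b_1(\Gamma_n;\F_p)\ge[\Gamma:\Gamma_n]$.
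\end{proof}

\end{document}
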